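\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\U}{\mathrm U}
\newcommand{\dd}{\mathrm d}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\ep}{\epsilon}
\newcommand{\ga}{\gamma}
\newcommand{\la}{\lambda}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\vol}{vol}
\begin{document}
\title{Obstructions to the smoothness of\\ special Lagrangian fibrations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

A {\it special Lagrangian fibration} $f:M\to B$ divides a Calabi--Yau $m$-fold $M$ into compact special Lagrangian $m$-folds ({\it SL $m$-folds}), most of which are tori and some of which are singular. Strominger, Yau and Zaslow \cite{SYZ} proposed that Mirror Symmetry is a duality between such fibrations. The definition does not need the K\"ahler metric to be Ricci-flat, so it makes sense in any {\it almost Calabi--Yau $m$-fold}.

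Gross \cite{Gr1} developed a theory of these fibrations on the assumption that $f$ is {\it smooth}. He \cite{Gr2} and Ruan \cite{Ru} then found topological models for the quintic and its mirror. Their discriminants are trivalent graphs, whose vertices carry {\it positive} and {\it negative} fibres, of Euler characteristics $1$ and $-1$. In 2000 Joyce \cite{Jo1} challenged the smoothness assumption, with two predictions:
\begin{itemize}
\item[(A)] If the K\"ahler form is generic in its class, then SL fibrations of an almost Calabi--Yau 3-fold are not smooth.
\item[(B)] The negative fibre does not occur in a smooth SL fibration, however special the K\"ahler form is.
\end{itemize}
We shall prove both. Following \cite[Assumption 1.6]{Gr1}, {\it smooth} means that $f$ is $C^\infty$ and is a submersion at the nonsingular points of its fibres. Nothing is assumed about the shape of the singularities or of the discriminant.

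Our first main result, Theorem \ref{main1}, holds in all dimensions $m\ge3$. If $M$ is compact and is not finitely covered by a torus, then {\it for a residual set of K\"ahler forms in each K\"ahler class, $M$ has no smooth SL fibration}. Our second, Theorem \ref{main2}, is for $m=3$ and holds for every K\"ahler form, including the Ricci-flat ones. It says that {\it a fibre of a smooth SL fibration with $b^3=1$ and $b^2\ne0$ has nonnegative Euler characteristic}. So the Gross--Ruan fibrations can never be made both smooth and special Lagrangian.

Joyce's evidence for (A) was that the singular fibres of a smooth fibration are typically singular along curves, which ought not to be a generic phenomenon. He supported this with $\U(1)$-invariant fibrations of open sets in $\C^3$, including a smooth one which deforms to non-smooth ones, and presented the compact case as an argument short of proof. Casta\~no-Bernard and Matessi \cite{CM} and Evans and Mauri \cite{EM} constructed Lagrangian versions of the negative vertex, which are piecewise smooth and continuous respectively. The analytic existence results that begin with Li \cite{Li} concern regions free of singular fibres. Recently Yuan \cite{Yu} gave a K\"ahler form on the noncompact surface $(\C^*)^2$ with no SL fibration by compact fibres. We know of no earlier proof of (A) or (B).

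The method comes from Joyce's deformation theory for isolated conical singularities \cite{Jo2}. There, homogeneous harmonic functions on the tangent cone give obstructions to deforming a singular SL $m$-fold, and every obstruction can be reached by a K\"ahler potential supported away from the singularities \cite[\S6, \S9]{Jo2}. Joyce uses this to make moduli spaces smooth. We apply the same idea to non-isolated singularities, and use it to destroy fibrations. Two further points make this possible without a nonlinear deformation theory for the singular fibres. We choose potentials which preserve a whole hypersurface of fibres, and we show that smoothness of the perturbed fibration forces an obstruction to vanish.

Section \ref{s2} collects background, and \S\ref{s3} describes the simplest singularities of a smooth fibration. In \S\ref{s4} we construct the obstruction, and in \S\ref{s5} we prove (A). Section \ref{s6}, which proves (B), again studies harmonic functions on singular fibres. It compares their flux with the rate of expansion of a Hamiltonian flow.

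\section{Special Lagrangian geometry}
\label{s2}

\subsection{SL $m$-folds and their deformations}

Our references are Harvey and Lawson \cite{HL} and Joyce \cite[\S2]{Jo2}. We take $m\ge3$ throughout.

\begin{dfn}
An {\it almost Calabi--Yau $m$-fold} $(M,J,\om,\Om)$ is a connected complex $m$-manifold with a K\"ahler form $\om$ and a nowhere zero holomorphic $m$-form $\Om$. We assume $M$ compact only where this is stated. Put $g=\om(\,\cdot\,,J\,\cdot\,)$, and define $\psi>0$ by
\[
\psi^{2m}\om^m/m!=(-1)^{m(m-1)/2}(i/2)^m\Om\wedge\bar\Om .
\]
An {\it SL $m$-fold} is a real $m$-submanifold $L$ on which $\om$ and $\Im\Om$ vanish. It is calibrated by $\Re\Om$ for the metric $\psi^2g$. An {\it SL cycle} is an integral current without boundary which is calibrated in the same way.
\end{dfn}

On an SL $m$-fold we compute lengths and gradients using $g$, but volumes, integrals and divergences using $\dd V=\Re\Om|_L=\psi^m\dd V_g$. The words {\it coclosed} and {\it harmonic} are meant in this sense. For any vector field $v$ of $M$ along $L$ we have the pointwise identity
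\begin{equation}
\iota_v\Im\Om|_L=\pm\,\psi^m*(\iota_v\om|_L).
\label{star}
\end{equation}
If $v$ is the variation of a family of SL $m$-folds then $\iota_v\om|_L$ and $\iota_v\Im\Om|_L$ are closed, so $\iota_v\om|_L$ is closed and coclosed. This leads to McLean's Theorem \cite{Mc}, \cite[\S2.3]{Jo2}.

\begin{thm}
The SL $m$-folds which are $C^2$-close to a compact nonsingular SL $m$-fold $L$ form a manifold of dimension $b^1(L)$.
\label{mclean}
\end{thm}

\subsection{Results from Geometric Measure Theory}

We use the following standard facts \cite{Si}, in a fixed compact part of $M$. A sequence of SL cycles of bounded volume has a subsequence converging to an SL cycle, as currents, as varifolds, and in Hausdorff distance. The same holds locally for rescalings. By monotonicity, a small ball of radius $r$ centred on the support of an SL cycle of bounded volume contains volume between $cr^m$ and $Cr^m$. For an SL immersion of a closed manifold, the lower bound holds for each component of the preimage of the ball which passes through its centre.

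We also need three deeper theorems. The first is Almgren's \cite{Al}.

\begin{thm}
The support of an SL cycle is a smooth embedded submanifold outside a closed set of Hausdorff dimension at most $m-2$.
\label{almgren}
\end{thm}

The second follows from De Lellis, Spadaro and Spolaor \cite{DSS}, as explained by Doan and Walpuski \cite[\S4--\S5]{DW}. See also Rivi\`ere and Tian \cite{RT}.

\begin{thm}
Let $C$ be an integral $2$-cycle in an almost complex manifold $(W,I)$, whose tangent planes are positively oriented complex lines. Near any point $x$, the support of $C$ is the union of the images of finitely many injective $I$-holomorphic discs $c:(D,0)\to(W,x)$. These are immersions away from $0$, and meet each other only at $x$.
\label{curves}
\end{thm}

The third is due to Naber and Valtorta \cite[Th.~1.4]{NV}. A varifold is called {\it $(j,\ep)$-symmetric} on a ball if, after rescaling the ball to unit size, it is $\ep$-close there to a cone invariant under translation by a $j$-plane.

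\begin{thm}
Let $T$ be a stationary integral varifold of mass at most $v$, in a fixed compact part of a Riemannian manifold. The set of $x$ in its support such that $T$ is $(j+1,\ep)$-symmetric on no ball about $x$ of radius less than $r_0$ has $j$-dimensional Hausdorff measure at most $C(v,\ep,r_0)$.
\label{nv}
\end{thm}

\section{Smooth special Lagrangian fibrations}
\label{s3}

\subsection{The Hamiltonian flows}

\begin{dfn}
Let $B$ be a smooth $m$-manifold and $f:M\to B$ a proper, surjective $C^\infty$ map. Write $L_b=f^{-1}(b)$. Let $L_b'$ be the set of points near which $L_b$ is a smooth embedded $m$-submanifold, and put $\Sing L_b=L_b\setminus L_b'$. We call $f$ a {\it smooth SL fibration} if for all $b\in B$,
\begin{itemize}
\item[(i)] $L_b$ is connected and is the support of an SL cycle, and
\item[(ii)] $\dd f$ is surjective at each point of $L_b'$.
\end{itemize}
Thus the critical points of $f$ are exactly the singular points of its fibres. The {\it rank} of $x\in M$ is the rank of $\dd f|_x$. Write $\Delta\subset B$ for the set of critical values, and $\Delta_*\subseteq\Delta$ for the image of the points of rank at most $m-3$.
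\label{fibdef}
\end{dfn}

In local coordinates on $B$ write $f=(f_1,\ldots,f_m)$, and define vector fields $X_i$ by $\om(\,\cdot\,,X_i)=\dd f_i$. The $f_i$ Poisson commute at regular points, and hence everywhere. For $\xi\in\R^m$ put $X_\xi=\sum\xi_iX_i$. The time one flows $\Phi_\xi$ of the $X_\xi$ form an action of $\R^m$ preserving $f$, and the dimension of the orbit of $x$ is the rank of $x$. On $L_b'$ the $X_i$ are a frame, and we write $\alpha_1,\ldots,\alpha_m$ for the dual coframe.

The next lemma is essentially in Gross \cite[\S1--\S2]{Gr1}.

\begin{lem}
{\rm(a)} Each component of $L'_b$ is an orbit $\R^m/\Lambda$, with $\Lambda$ discrete. The $\alpha_j$ are closed and coclosed.

{\rm(b)} Critical points have rank at most $m-2$. The Hausdorff dimensions of $\Delta$ and $\Delta_*$ are at most $m-2$ and $m-3$.

{\rm(c)} All the $L'_b$ have the same volume, and each component of $L'_b$ defines an SL cycle.
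\label{basic}
\end{lem}

\begin{proof}
Orbits in $L_b'$ are open. If $v$ is a vector field along $L'_b$ with $\dd f_i(v)=\delta_{ij}$, then $v$ is the variation of a family of fibres and $\iota_v\om|_{L'_b}=\alpha_j$. This gives (a). The orbit of a critical point lies in $\Sing L_b$, so its dimension is at most $m-2$ by Theorem \ref{almgren}. The rest of (b) is Federer's form of Sard's Theorem \cite[3.4.3]{Fe}.

By (b), the set $B\setminus\Delta$ is connected and dense, and so $\int_{L_b}\Re\Om$ is constant on it. For any $b$, a limit of nonsingular fibres approaching $L_b$ is an SL cycle supported in $L_b$. It has multiplicity one on $L'_b$ by (ii), so it equals $L'_b$. Finally, the boundary of a component of $L'_b$ is a flat $(m-1)$-chain supported in a set of $(m-1)$-dimensional measure zero, so it vanishes \cite[4.1.20]{Fe}.
\end{proof}

\subsection{Singular points of rank $m-2$}

Put $k=m-2$, and let $x\in L=f^{-1}(0)$ have rank $k$. Choose the coordinates so that $\dd f_1,\ldots,\dd f_k$ are independent at $x$. Let $W$ be a small 4-manifold through $x$ in $\{f_1=\cdots=f_k=0\}$, transverse to $X_1,\ldots,X_k$. We write $\Phi_t$ for $\Phi_{(t,0,0)}$ when $t\in\R^k$.

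\begin{prop}
Near $x$, the fibre $L$ is the union of the images of finitely many maps
\[
\Psi(t,u)=\Phi_t(c(u)),\qquad (t,u)\in\R^k\times\C\ \text{small},
\]
which we call its {\rm branches} at $x$. Here each $c:(D,0)\to(W,x)$ is smooth, injective and an immersion away from $0$, and different $c$ meet only at $x$. In coordinates centred at $x$ we have
\begin{equation}
c(u)=A(u^Q)+O(|u|^{Q+1}),
\label{taylor}
\end{equation}
where $Q\ge1$, and $A:\C\to T_xW$ is real linear and injective with $A^*\om=0$. Either some branch has $Q\ge2$, or there are at least two branches. Near $x$ we have $\Sing L=\{\Phi_t(x):t\text{ small}\}$.
\label{branches}
\end{prop}

\begin{proof}
The flows identify $\{f_1=\cdots=f_k=0\}$ near $x$ with an open set in $\R^k\times W$, and $L$ with $\R^k\times C$, where $C=L\cap W$. As $L$ is an integral cycle, so is $C$.

At $w\in W$ let $E\cong\C^2$ be the Hermitian complement of the complex span of $X_1,\ldots,X_k$. The tangent space of $\{f_1=\cdots=f_k=0\}$ is $\langle X_1,\ldots,X_k\rangle_\R\oplus E$, so projection identifies $T_wW$ with $E$. For an oriented plane $\Pi\subset T_wW$, the $m$-plane $\langle X_1,\ldots,X_k\rangle\oplus\Pi$ is special Lagrangian exactly when the image of $\Pi$ in $E$ is special Lagrangian for $\om$ and $\Om(X_1,\ldots,X_k,\,\cdot\,,\,\cdot\,)$. The oriented SL planes in $\C^2$ are the complex lines of a second complex structure. We obtain a smooth almost complex structure $I$ on $W$, and Theorem \ref{curves} applies to $C$.

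A nonconstant $I$-holomorphic map vanishes to finite order, and its leading Taylor term is holomorphic \cite[Ch.~2]{MS}. This gives \eqref{taylor}. If there were only one branch and it had $Q=1$, then $x$ would lie in $L'$. The last statement is now clear.
\end{proof}

We show next that there is a singular fibre with no worse points than these.

\begin{prop}
If $M$ is compact and is not finitely covered by a torus, then $\Delta\ne\Delta_*$.
\label{goodfibre}
\end{prop}

\begin{proof}
Suppose $\Delta=\Delta_*$, and let $Z$ be the critical set. Its image has dimension at most $m-3$, and it meets each fibre in dimension at most $m-2$. So the topological dimension of $Z$ is at most $2m-5$, by \cite[Th.~VI.7]{HW}. Hence $\check H^{2m-4}(Z,\R)=0$, and by Alexander duality $H^4(M,\R)\to H^4(M\setminus Z,\R)$ is injective.

On $M\setminus Z$ we have $TM\cong\ker\dd f\otimes\C\cong f^*T^*B\otimes\C$. Thus $c_2(M)=[f^*\tau]$ in $H^4(M,\R)$, for a closed 4-form $\tau$ on $B$. At regular points $\om$ lies in the ideal generated by $\dd f_1,\ldots,\dd f_m$. So $f^*\tau\wedge\om^{m-2}$ lies in the $(m+2)$-th power of this ideal, which is zero. Therefore $c_2(M)\cdot[\om]^{m-2}=0$. It follows that Yau's Ricci-flat metric in $[\om]$ is flat \cite{Ya}, and $M$ is finitely covered by a torus.
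\end{proof}

\section{The obstruction space}
\label{s4}

In this section $L$ is a fibre over a point of $\Delta\setminus\Delta_*$. By Proposition \ref{branches}, $\Sing L$ is a nonempty compact $k$-manifold, made of finitely many orbits.

\subsection{Solving Poisson's equation on $L'$}

\begin{dfn}
Let $\mathcal G$ be the closure of $\{\nabla h:h\in C_c^\infty(L')\}$ in the space of $L^2$ vector fields on $L'$. Its elements are gradients, and its orthogonal complement consists of the divergence-free fields. For $Y\in L^2$, write $\nabla H_Y$ for the projection of $Y$ to $\mathcal G$. This defines $H_Y$ up to a locally constant function.
\end{dfn}

\begin{lem}
If $H\in W^{1,2}_{\rm loc}(L')$ and $\nabla H\in L^2$, then $\nabla H\in\mathcal G$. If also $Y-\nabla H$ is divergence-free, then $H=H_Y$.
\label{capacity}
\end{lem}

\begin{proof}
By truncation we may suppose $H$ bounded. Let $r$ be the distance to $\Sing L$. Monotonicity gives $\vol(L\cap\{r<s\})\le Cs^2$. Let $\zeta_s$ be $0$ for $r\le s^2$, be $1$ for $r\ge s$, and be linear in $\log r$ in between. Then $\int|\nabla\zeta_s|^2\le C/|\log s|$, so $\nabla(\zeta_sH)\to\nabla H$ in $L^2$ as $s\to0$.
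\end{proof}

\subsection{The leading term along a branch}

Let $\Psi$ be a branch at $x$, with $Q$ and $A$ as in \eqref{taylor}. Let $g_0$ be the pull-back of $g|_x$ under $(t,u)\mapsto\sum t_iX_i(x)+A(u^Q)$. Then $(\R^k\times\C,g_0)$ is the $Q$-fold cover of Euclidean $\R^m$ branched along $\R^k$. It is a cone, with dilations $\delta_s(t,u)=(st,s^{1/Q}u)$. Let $\varrho$ be the distance from its vertex, and put $P_s=\{\varrho<s,\ u\ne0\}$. Fix a small $s_0$, and use $\Psi$ to regard $P_{2s_0}$ as a subset of $L'$.

As $c$ is smooth we may differentiate \eqref{taylor}. Since $|t|+|u|=O(\varrho^{1/Q})$, we get
\begin{equation}
|g-g_0|_{g_0}+|\psi-\psi(x)|=O(\varrho^{1/Q}).
\label{metric}
\end{equation}

By separation of variables, a $g_0$-harmonic function of finite energy on $P_s$ is a sum of homogeneous ones, of degrees $j/Q+n$ for integers $j,n\ge0$. Terms of different degrees are orthogonal in energy on every $P_s$. Let $\mathcal V$ be the space of those of degree $1/Q$. All the other nonconstant terms have degree at least $2/Q$. If $Q=1$ then $\mathcal V$ is the space of linear functions. If $Q\ge2$ then $\mathcal V$ has dimension 2, and its elements depend only on $u$.

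Put $a=m/2-1+1/Q$ and $\kappa=1/(2Q)$. Give $\mathcal V$ the norm for which the $g_0$-energy of $\ell$ on $P_s$ is $s^{2a}|\ell|^2$. For vector fields on $L'$ define
\[
\|Y\|_\Psi=\|Y\|_{L^2(L')}+\sup_{s\le s_0}s^{-a-\kappa}\|Y\|_{L^2(P_s)} .
\]
The next result is proved by a standard iteration of Campanato type.

\begin{prop}
If $\|Y\|_\Psi<\infty$, there is a unique $\ell_\Psi(Y)\in\mathcal V$ with
\[
s^{-a}\|\nabla(H_Y-\ell_\Psi(Y))\|_{L^2(P_s)}\to0\qquad\text{as }s=2^{-j}s_0\to0 .
\]
It is linear in $Y$, and $|\ell_\Psi(Y)|\le C\|Y\|_\Psi$. If $Y$ has compact support in $L'$, then $s^{-1/Q}H_Y\circ\delta_s\to\ell_\Psi(Y)$ locally uniformly on $P_1$ along this sequence, after subtracting constants.
\label{leading}
\end{prop}

\begin{proof}
Write $H=H_Y$, and use $g_0$ for norms on $P_s$. Let $\ell_s\in\mathcal V$ minimize $\|\nabla(H-\ell)\|_{L^2(P_s)}$, and call the minimum $s^ae(s)$. Put $N(s)=\|Y\|_\Psi+|\ell_s|+e(s)$, so that $N(s_0)\le C\|Y\|_\Psi$.

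Let $h$ minimize the $g_0$-energy on $P_s$ among functions equal to $H$ outside $P_s$. By Lemma \ref{capacity} we may test the equation $\operatorname{div}(\nabla H-Y)=0$ against $H-h$. With \eqref{metric} this gives
\[
\|\nabla(H-h)\|_{L^2(P_s)}\le C\bigl(\|Y\|_{L^2(P_s)}+s^{2\kappa}\|\nabla H\|_{L^2(P_s)}\bigr)\le Cs^{a+\kappa}N(s).
\]
As $H-h$ is orthogonal in energy to harmonic functions, the term of degree $1/Q$ in $h$ is $\ell_s$. The other nonconstant terms have degree at least $1/Q+2\kappa$, so
\[
\|\nabla(h-\ell_s)\|_{L^2(P_{s/2})}\le2^{-a-2\kappa}\|\nabla(h-\ell_s)\|_{L^2(P_s)}\le2^{-a-2\kappa}s^ae(s).
\]
Therefore
\[
e(s/2)\le2^{-2\kappa}e(s)+Cs^\kappa N(s),\qquad |\ell_{s/2}-\ell_s|\le Cs^\kappa N(s).
\]
In particular $N(s/2)\le(1+Cs^\kappa)N(s)$, so $N(2^{-j}s_0)\le C\|Y\|_\Psi$ for all $j$. Hence $\ell_s$ converges and $e(s)\to0$ along this sequence. Uniqueness and linearity are clear. If $Y$ has compact support then $H$ is harmonic on $P_s$ for small $s$, and interior elliptic estimates give the last statement.
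\end{proof}

\subsection{The obstruction map}

\begin{dfn}
Fix $x\in\Sing L$. By Proposition \ref{branches} there are two cases.
\begin{itemize}
\item[(I)] Some branch $\Psi_0$ at $x$ has $Q\ge2$. Choose a small $t_1\ne0$ in $\R^k$, and let $\Psi_1=\Phi_{t_1}\circ\Psi_0$, which is a branch at $\Phi_{t_1}(x)\ne x$. Put $\Theta(Y)=\ell_{\Psi_0}(Y)-\ell_{\Psi_1}(Y)$, a function of $u$.
\item[(II)] All branches at $x$ have $Q=1$. Choose two of them, $\Psi_0$ and $\Psi_1$, and put $\Theta(Y)=(\ell_{\Psi_0}(Y)-\ell_{\Psi_1}(Y))|_{u=0}$, a linear function of $t$.
\end{itemize}
Take $s_0$ so small that the sets $P_{2s_0}$ of $\Psi_0$ and $\Psi_1$ are disjoint. In both cases $\Theta$ is a linear map to a finite-dimensional space $\mathcal O$, the {\it obstruction space}. It is bounded for the norm $\|Y\|_{\Psi_0}+\|Y\|_{\Psi_1}$.
\end{dfn}

Here is what $\Theta$ obstructs.

\begin{thm}
{\rm(a)} Let $Y$ be a $C^1$ vector field with compact support in $L'$. If the functions $X_jH_Y$ are Lipschitz with respect to distance in $M$, then $\Theta(Y)=0$.

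{\rm(b)} There is a smooth $Y$ with compact support in $L'$ and $\Theta(Y)\ne0$.
\label{obstruction}
\end{thm}

\begin{proof}
Write $H=H_Y$ and $\ell_i=\ell_{\Psi_i}(Y)$. Integrating the Lipschitz bound along the flow gives
\begin{equation}
|H(\Phi_tp)-H(p)-H(\Phi_tp')+H(p')|\le C|t|\,d_M(p,p')
\label{second}
\end{equation}
for $p,p'\in L'$ and $|t|\le1$.

In case (I) take $t=t_1$, $p=\Psi_0(0,s^{1/Q}u)$ and $p'=\Psi_0(0,s^{1/Q}u')$. The right side of \eqref{second} is $O(s)$, by \eqref{taylor}. Dividing by $s^{1/Q}$ and letting $s\to0$, we find that $\ell_0-\ell_1$ has the same value at $u$ and $u'$. As it is homogeneous of positive degree, it is zero.

In case (II) replace $t$ by $st$, and take $p=\Psi_0(0,su)$ and $p'=\Psi_1(0,su)$. The right side is $O(s^2)$. Dividing by $s$ gives $\ell_0(t,0)=\ell_1(t,0)$ in the limit. This proves (a).

For (b) we work on the branch $\Psi_0$. Choose $\ell\ne0$ in $\mathcal V$, with $\ell|_{u=0}\ne0$ in case (II). The form $*_0\dd\ell$ is closed and homogeneous of positive degree. Contracting with $\varrho\,\partial_\varrho$, we can write it as $\dd\tau$ with $|\tau|=O(\varrho|\dd\ell|)$. Let $\zeta(\varrho)$ be a cut-off function which is 1 near the vertex and 0 for $\varrho\ge s_0$. Define $Z$ and $Y$ on $L'$ by
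\[
\iota_Z\dd V=\psi(x)^m\,\dd(\zeta\tau),\qquad Y=\nabla(\zeta\ell)-Z .
\]
Then $Z$ is divergence-free and $L^2$, so $H_Y=\zeta\ell$ by Lemma \ref{capacity}. Near the vertex \eqref{metric} gives $|Y|=O(\varrho^{2\kappa}|\dd\ell|)$, and so $\|Y\|_{L^2(P_s)}=O(s^{a+2\kappa})$. Hence $\ell_{\Psi_0}(Y)=\ell$ and $\ell_{\Psi_1}(Y)=0$, so that $\Theta(Y)\ne0$.

Replacing $Y$ by zero on $P_s$ changes it by $O(s^\kappa)$ in our norms. What remains can be approximated in $L^2$ by smooth fields with compact support in $P_{2s_0}\setminus P_{s/2}$. As $\Theta$ is bounded, (b) follows.
\end{proof}

\section{Generic K\"ahler forms}
\label{s5}

In this section $M$ is compact and is not finitely covered by a torus.

\subsection{A perturbation which destroys a fibration}

Limits of smooth SL fibrations need not satisfy Definition \ref{fibdef}, so we use a weaker notion which is preserved by limits.

\begin{dfn}
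A $C^3$ map $F$ from an open set in $M$ to an $m$-manifold is {\it weakly SL} for $\om$ if $\om$ and $\Im\Om$ vanish on $\ker\dd F$ wherever $\dd F$ is surjective.
\end{dfn}

\begin{lem}
Let $F$ be weakly SL, and let $T$ be an SL $m$-torus on which $F$ is constant and $\dd F$ is surjective. Then $F$ is constant on every SL $m$-fold which is sufficiently $C^2$-close to $T$.
\label{unique}
\end{lem}

\begin{proof}
The level sets of $F$ near $T$ are SL tori, smooth by elliptic regularity. They define a continuous injection from an open set in $\R^m$ to the $m$-manifold of Theorem \ref{mclean}. Its image is open, by invariance of domain.
\end{proof}

Write $\dd^ch=-\dd h\circ J$.

\begin{prop}
Let $f:M\to B$ be a smooth SL fibration for $\om$. Then there is $\varphi\in C^\infty(M)$ with the following property. There is no sequence of nonzero $\ep\to0$ and maps $f^\ep:M\to B$ such that $f^\ep$ is weakly SL for $\om^\ep=\om+\ep\,\dd\dd^c\varphi$ and $f^\ep\to f$ in $C^3$.
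\label{destroy}
\end{prop}

\begin{proof}
{\it Step 1: the choice of $\varphi$.} By Proposition \ref{goodfibre} there is a fibre $L$ as in \S\ref{s4}. Take coordinates on $B$ with $L=f^{-1}(0)$, and a local section $\sigma$ of $f$ through a point of $L'$.

Call a linear function $l$ on $\R^m$ {\it good} if $\dd(l\circ f)$ has no zeros on $L$, and $\ker l$ contains an open ray from $0$ which misses $\Delta$. The first condition excludes finitely many proper subspaces, one for each orbit in $L$. Almost every ray misses $\Delta$, by Lemma \ref{basic}(b). So the good functions are dense, and include a basis. Expand the field of Theorem \ref{obstruction}(b) in the corresponding frame. After a linear change of coordinates we find that $b_1$ is good and
\begin{equation}
\Theta(\chi X_1)\ne0\qquad\text{for some }\chi\in C_c^\infty(L').
\label{nonzero}
\end{equation}

Choose a small ball $U$ about $0$ such that $\sigma$ is defined near $\bar U$ and $\dd f_1\ne0$ on $f^{-1}(\bar U)$. Put $\Sigma=U\cap\{b_1=0\}$ and $N=f^{-1}(\Sigma)$, a smooth hypersurface in $f^{-1}(U)$. Let $R\subset\Sigma\setminus\Delta$ be an open radius of $U$, and fix $b^*\in R$. Extend $\chi$ smoothly to $M$, with support in $f^{-1}(U)$ and disjoint from $L_{b^*}$ and from the critical set. Put $\varphi=\frac12\chi f_1^2$. As $\dd^cf_1=g(X_1,\,\cdot\,)=X_1^\flat$, we have
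\begin{equation}
\om^\ep=\om+\ep\chi\,\dd f_1\wedge X_1^\flat\qquad\text{at points of }N.
\label{omeps}
\end{equation}
So $L_b$ is still special Lagrangian for $\om^\ep$, for every $b\in\Sigma$.

Suppose that the maps $f^\ep$ exist. On $f^{-1}(U)$ replace $f^\ep$ by $(f^\ep\circ\sigma)^{-1}\circ f^\ep$, so that $f^\ep\circ\sigma={\rm id}$. Define
\[
q=(\dd f^\ep-\dd f)\bigl(\nabla f_1/|\nabla f_1|^2\bigr):f^{-1}(U)\to\R^m .
\]
This is $C^2$, and tends uniformly to zero with $\ep$.

{\it Step 2: the fibres over $R$ are level sets of $f^\ep$.} Let $\mathcal S$ be the interior in $\Sigma$ of the set of $b\in\Sigma\setminus\Delta$ with $f^\ep\equiv b$ on $L_b$.

Near $L_{b^*}$ we have $\om^\ep=\om$. For small $\ep$ and $b$ near $b^*$, the level set of $f^\ep$ through $\sigma(b)$ is therefore an SL torus for $\om$, and it is $C^2$-close to $L_{b^*}$. Lemma \ref{unique}, applied to $f$, shows that it is $L_b$. So $b^*\in\mathcal S$.

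Suppose $b\in\Sigma\setminus\Delta$ is a limit of points of $\mathcal S$. As $f^\ep=f$ on the open subset $f^{-1}(\mathcal S)$ of $N$, continuity gives $f^\ep\equiv b$ on $L_b$, and $\dd f^\ep=\dd f$ on $TN|_{L_b}$. That is,
\begin{equation}
\dd f^\ep=\dd f+q\,\dd f_1\qquad\text{along }L_b .
\label{dfeps}
\end{equation}
As $q$ is small, $\dd f^\ep$ is surjective along $L_b$. Now apply Lemma \ref{unique} to $f^\ep$ and $\om^\ep$. It shows that $f^\ep$ is constant on $L_{b'}$ for all $b'\in\Sigma$ near $b$, so $b\in\mathcal S$. Thus $\mathcal S$ is open and closed in $\Sigma\setminus\Delta$. It therefore contains $R$, and \eqref{dfeps} holds for all $b\in R$.

{\it Step 3: the obstruction vanishes.} Fix a small $\ep$, and define
\[
w=(1,0,\ldots,0)-\frac q{1+q_1},\qquad Y=\ep\chi w_1X_1 .
\]
Let $b\in R$, and let $v$ be the normal vector field along $L_b$ with $\dd f(v)=w$. By \eqref{dfeps} we have $\dd f^\ep(v)=(1,0,\ldots,0)$. So $v$ is the variation of a family of level sets of $f^\ep$, and both $\iota_v\om^\ep$ and $\iota_v\Im\Om$ are closed on $L_b$. Now $\iota_v\om|_{L_b}=\sum w_j\alpha_j$. By \eqref{omeps}, and \eqref{star} for the original metric,
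\[
\beta=\sum w_j\alpha_j+Y^\flat\ \text{ is closed},\qquad\sum w_j\alpha_j\ \text{ is coclosed}.
\]

On the torus $L_b$ write $\beta=\sum c_j(b)\alpha_j+\dd H_b$. The constant $c_j(b)$ is the mean of $\beta(X_j)$ for Haar measure, so it is bounded independently of $b$. The form $\dd H_b-Y^\flat$ is coclosed, so $\|\dd H_b\|_{L^2}\le\|Y\|_{L^2(L_b)}$, which is also bounded.

Let $b\to0$ in $R$ along a sequence for which $c_j(b)\to c_j$. The $L_b$ converge smoothly to $L'$ on compact sets. Hence the 1-form $\sum(w_j-c_j)\alpha_j+Y^\flat$ on $L'$ is closed, has no periods, and is $L^2$ by Fatou's Lemma. It differs from $Y^\flat$ by a coclosed form. By Lemma \ref{capacity} it is $\dd H_Y$. Therefore
\[
X_jH_Y=w_j-c_j+g(Y,X_j),
\]
which is the restriction of a $C^1$ function on a neighbourhood of $L$ in $M$. Theorem \ref{obstruction}(a) gives $\Theta(\chi w_1X_1)=0$.

Finally let $\ep\to0$. Then $\chi w_1X_1\to\chi X_1$ uniformly, with fixed compact support in $L'$. So $\Theta(\chi X_1)=0$, contradicting \eqref{nonzero}.
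\end{proof}

\subsection{The first main result}

The K\"ahler forms in a fixed class, with the $C^\infty$ topology, form a Baire space $\mathcal K$. A subset is {\it residual} if it contains a countable intersection of dense open sets. Such a subset is dense.

\begin{thm}
Let $(M,J,\om_0,\Om)$ be a compact almost Calabi--Yau $m$-fold with $m\ge3$, which is not finitely covered by a torus. Then for a residual set of K\"ahler forms $\om$ in the class of $\om_0$, there is no smooth SL fibration of $(M,J,\om,e^{i\theta}\Om)$, for any phase $\theta$ and over any base.
\label{main1}
\end{thm}

\begin{proof}
The phase is determined by the homology class of a fibre, and there are countably many compact smooth manifolds $B$. So we may fix $\theta=0$ and $B$. Let $\mathcal P\subset\mathcal K\times C^\infty(M,B)$ be the set of pairs $(\om,f)$ with $f$ a smooth SL fibration for $\om$. Choose a countable base $\mathcal U_j$ for its topology, and let $E_j$ be the closure of the projection of $\mathcal U_j$ to $\mathcal K$. Each boundary $\partial E_j$ is closed and nowhere dense. It is enough to show that if $(\om,f)\in\mathcal P$, then $\om$ lies in some $\partial E_j$.

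Suppose not, and take $\varphi$ from Proposition \ref{destroy}. Given $n$, choose $\mathcal U_j$ containing $(\om,f)$, all of whose maps are within $1/n$ of $f$ in $C^4$. Then $\om$ is an interior point of $E_j$, so $\om^\ep\in E_j$ for some $\ep\in(0,1/n)$. Thus there are pairs in $\mathcal U_j$ whose K\"ahler forms converge to $\om^\ep$. By the Arzel\`a--Ascoli Theorem, a subsequence of their maps converges in $C^3$. The limit $f^\ep$ is weakly SL for $\om^\ep$, and is within $1/n$ of $f$ in $C^3$. Letting $n\to\infty$ contradicts Proposition \ref{destroy}.
\end{proof}

For example, let $M=K3\times T^2$. Hyperk\"ahler rotation of an elliptic fibration with reduced fibres gives a smooth SL fibration for a Ricci-flat product metric. The theorem shows that arbitrarily small changes of the K\"ahler potential remove all smooth SL fibrations at once. Tori have to be excluded, since a linear SL fibration of a flat torus has no singular fibres and survives small perturbations.

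\section{Negative fibres}
\label{s6}

Now let $m=3$. The K\"ahler form is arbitrary, and $M$ need not be compact. Until \S\ref{s64} we fix a singular fibre $L=f^{-1}(0)$ such that {\it $L'$ is connected and not simply connected}. We replace $B$ by a small ball about $0$, and $M$ by its preimage.

\subsection{The circle action}

\begin{lem}
The coordinates on $B$ can be chosen so that $X_3$ generates an action of $\U(1)=\R/\Z$ on $M$, which is free on $L'$. The components of its fixed set are points and symplectic surfaces. The set $\Sing L$ has at most two components, and each is a point, a circle, or a subset of a fixed surface.
\label{circle}
\end{lem}

\begin{proof}
We have $L'=\R^3/\Lambda$ with $\Lambda$ of rank 1 or 2. So $L'$ has at most two ends, and $\Sing L$ at most two components. Let $\sigma$ be a local section through $L'$. By the Implicit Function Theorem, a primitive element of $\Lambda$ extends to a smooth 1-form $\xi$ on $B$ with $\Phi_{\xi(b)}\sigma(b)=\sigma(b)$. Then $\Phi_{\xi(b)}$ is the identity on $L_b$ for $b\notin\Delta$, and so for all $b$. The form $\xi$ is closed on $B\setminus\Delta$ by \cite{Du}, and so on $B$. We take its primitive as the third coordinate.

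The fixed set is a union of symplectic submanifolds. It lies in the critical set, which has dimension at most $1+1$ by \cite[Th.~VI.7]{HW}. If a point of $\Sing L$ is not fixed, it has rank 1. Its $\U(1)$-orbit is then a component of $\Sing L$, by Proposition \ref{branches}.
\end{proof}

Let $S$ be a fixed surface. All the flows preserve $S$. For $x\in S$ we have a symplectic splitting $T_xM=T_xS\oplus N_x$, where $\U(1)$ has nonzero weights on $N_x$. If $X_\xi(x)=0$, the linearization $\dd X_\xi|_x$ preserves this splitting.

\begin{lem}
Let $x\in S\cap L_b$ have rank $1$, and choose $f_1,f_2$ so that $X_2(x)=0$. Then $\dd X_2|_x$ has exactly two eigenvalues with positive real part. The fibre $L_b$ has exactly two branches at $x$, both with $Q=1$. The flow of $X_2$ contracts one towards the orbit of $x$, and expands the other.
\label{node}
\end{lem}

\begin{proof}
In Proposition \ref{branches} take $W$ to be $\U(1)$-invariant, with coordinates in which the action is linear. Then $T_xW=N_x$. Each disc $c(D)$ is invariant near $x$, and so is the Lagrangian plane $\Pi=A(\C)$. As $N_x/\Pi\cong\Pi^*$ and the action is effective, the weights are $\pm1$. A small orbit in $c(D)$ winds once round $x$, since otherwise it would enclose another fixed point. Its equivariant projection to $\Pi$ has winding number $\pm Q$ by \eqref{taylor}, and $\pm1$ by linearity. So $Q=1$.

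Let $\rho$ be a radial coordinate on $c(D)$ for which $\U(1)$ acts by rotation, extended to the branch so that $X_1\rho=0$. The smooth function $X_2(\rho^2)$ is invariant under $X_1$ and $X_3$, so
\[
X_2\rho=\la\rho+O(\rho^3)\qquad\text{for some }\la\in\R .
\]
Now $\alpha_2=\dd\rho/X_2\rho$ is the differential of a harmonic function $\theta(\rho)$. If $\la=0$, then $\pm\theta\ge c\rho^{-2}$ for small $\rho$. But a positive harmonic function on the complement of a curve in a 3-manifold extends to a superharmonic function, and so is locally integrable. Hence $\la\ne0$.

The eigenvalues of $\dd X_2|_x$ have real part $\la$ on $\Pi$, and $-\la$ on $N_x/\Pi$. On $T_xS$ they are zero, since there $\dd X_2|_x$ is trace-free and kills $X_1(x)$. So the vector field induced by $X_2$ on $W$, by projecting along $X_1$, has a hyperbolic zero at $x$. Its stable and unstable discs lie in $L_b\cap W$, and each $c(D)$ agrees near $x$ with one of them.
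\end{proof}

Our aim is to show that every component of $\Sing L$ is a point or a circle. So {\it suppose that $\Gamma\subset S$ is a component which is neither}.

\begin{lem}
Every $y\in\Gamma$ has rank $0$, and $\dd X_\xi|_y$ has purely imaginary eigenvalues for all $\xi\in\R^3$.
\label{imaginary}
\end{lem}

\begin{proof}
At a point $y\in L$ of rank 0, no $\dd X_\xi|_y$ can have exactly two eigenvalues with positive real part. If one did, the points tending exponentially to $y$ in backward time would form an immersed surface in $L$, invariant under all the flows. As $\Sing L$ has dimension at most 1, this surface would meet $L'$. It would then contain a 3-dimensional orbit, which is absurd.

Suppose $x\in\Gamma$ has rank 1, and take $X_2$ as in Lemma \ref{node}. On the closure of the orbit of $x$, the field $X_2$ vanishes and $\dd X_2$ has constant characteristic polynomial. So this closure contains no point of rank 0. By Proposition \ref{branches} it is a compact 1-manifold which is open in $\Sing L$. Then $\Gamma$ is a circle, contrary to assumption.

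So each $y\in\Gamma$ is a non-isolated zero of $X_\xi|_S$. Hence $\dd X_\xi|_y$ is singular and trace-free on $T_yS$, and so nilpotent there. Its unstable subspace in $N_y$ is isotropic and $\U(1)$-invariant, and so has dimension 0 or 2. We have just excluded 2.
\end{proof}

\subsection{Nearby singular fibres}

\begin{prop}
There are $b_n\to0$ and closed orbits $\ga_n\subset S\cap L_{b_n}$ of rank $1$, which eventually lie in any given neighbourhood of $\Gamma$. Their diameters are at least some $d_0>0$, and their lengths are bounded.
\label{orbits}
\end{prop}

\begin{proof}
As $\Delta_*$ has dimension 0, we can choose $\ep_n\to0$ such that the sphere $|b|=\ep_n$ misses $\Delta_*$ and $\ep_n^2$ is a regular value of $|f|^2$ on $S$. Then $S\cap\{|f|=\ep_n\}$ is a finite union of circles. Each is invariant and consists of points of rank 1, so each is an orbit.

Take a small coordinate disc $D_S\subset S$ about $y\in\Gamma$, whose closure meets $L$ only in $\Gamma$, and a point $y'\in D_S\setminus L$. Suppose that along a subsequence, the largest diameter of a circle meeting $D_S$ tends to zero. Then each such circle bounds a small disc. This contains neither $y$ nor $y'$, since both lie in connected sets of fixed positive diameter which miss the circles. So a generic path in $D_S$ from $y$ to $y'$ crosses the circles an even number of times. But $|f|-\ep_n$ has opposite signs at $y$ and $y'$, a contradiction. We can thus choose $\ga_n$ meeting $D_S$, of diameter at least $d_0$. The $\ga_n$ are connected and accumulate only on $\Sing L$, so they approach $\Gamma$.

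Suppose that their lengths are unbounded. By Theorem \ref{nv}, after passing to a subsequence there are $x_n\in\ga_n$ tending to some $x\in\Gamma$, and $r_n\to0$, such that $L_{b_n}$ is $(2,1/n)$-symmetric on the ball of radius $r_n$ about $x_n$. Rescale about $x_n$ by $r_n^{-1}$, in a chart at $x$ in which $\U(1)$ acts linearly. A subsequence converges to an invariant SL cycle in $T_xM$. In the unit ball this is a nonzero cone invariant under translation by a 2-plane. By Theorem \ref{almgren} it is a multiple $jP$ of a plane, with $j\ge1$. As $P$ is invariant and Lagrangian, it is the sum of a line in $T_xS$ and a 2-plane in $N_x$.

Nonsingular fibres are dense, so $jP$ is also the limit in the unit ball of rescaled {\it nonsingular} fibres $T_n$. These are invariant, and do not meet $T_xS$. Let $t$ be an invariant linear function which is nonzero on $P\cap T_xS$, and let $\rho$ be an invariant norm of the $N_x$ component. Let $\eta$ be an invariant 1-form on $\{\rho>0\}$ with $\eta(X_3)=1$. Let $\zeta\ge0$ be a function on $\R$ of small support, equal to 1 near 0.

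The form $\dd t\wedge\dd\eta$ vanishes on $T_n$, as its contraction with the nonzero tangent vector $X_3$ is zero. For large $n$ the function $\zeta(t)\zeta(\rho)$ has compact support on the part of $T_n$ in the unit ball. Integrating over this part, Stokes' Theorem gives
\[
0=\int_{T_n}\dd\bigl(\zeta(t)\zeta(\rho)\,\dd t\wedge\eta\bigr)=\int_{T_n}\zeta(t)\zeta'(\rho)\,\dd\rho\wedge\dd t\wedge\eta .
\]
The last integrand is smooth on all of $T_xM$, so we may let $n\to\infty$. We get $0=\pm j\int\zeta(t)\,\dd t$, a contradiction.
\end{proof}

Write $L_n=L_{b_n}$. If $K\subset L'$ is a compact connected domain, then for large $n$ there are domains $K_n\subset L'_n$ converging smoothly to $K$. By Lemma \ref{basic}(c),
\begin{equation}
\vol(L_n\setminus K_n)\to\vol(L\setminus K).
\label{thin}
\end{equation}
As $L'$ is connected, we can make this limit as small as we like. Each component of $L'_n$ is an SL cycle, so its volume is bounded below. Hence $L'_n$ is connected for large $n$, and is one orbit $\R^3/\Lambda_n$.

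The contracting and expanding branches of Lemma \ref{node} are not exchanged as we go round $\ga_n$, so $L'_n$ has two ends at $\ga_n$. Therefore $\Lambda_n$ has rank 2, and $\Sing L_n=\ga_n$. Separating the branches gives a closed 3-manifold $\tilde L_n$ immersed in $M$, in which $\ga_n$ has two copies $\ga_n^\pm$. The flows lift to $\tilde L_n$. The circle acts freely on $L_n'\cong\R\times T^2$, as its weights along $\ga_n$ are $\pm1$. So {\it $\tilde L_n/\U(1)$ is a closed annulus, with boundary $\ga_n^+\cup\ga_n^-$}.

\subsection{A harmonic function with small gradient}

\begin{prop}
There are proper harmonic functions $G_n:L'_n\to\R$ without critical points, such that
\begin{equation}
\int_{L'_n}\langle\dd G_n,\dd\phi\rangle\,\dd V=\int_{\ga_n^+}\phi\,\psi^3\dd s-\int_{\ga_n^-}\phi\,\psi^3\dd s
\label{green}
\end{equation}
for all Lipschitz functions $\phi$ on $\tilde L_n$, where $\dd s$ is arc length. For each $K$ as above, $\sup_{K_n}|\dd G_n|\to0$.
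\label{potential}
\end{prop}

\begin{proof}
Let $\xi_n\in\R^3$ be a unit vector orthogonal to $\Lambda_n$, and put $\theta_n=\langle\xi_n,\,\cdot\,\rangle$ on $\R^3/\Lambda_n$. Then $\dd\theta_n=\sum_j\xi_{n,j}\alpha_j$. So $\theta_n$ is harmonic, $X_{\xi_n}\theta_n=1$, and $|\dd\theta_n|$ is bounded on $K_n$ uniformly in $n$. Choose the sign so that $\theta_n\to\pm\infty$ at $\ga_n^\pm$.

The 2-torus spanned by $\Lambda_n$ acts on $\tilde L_n$. Let $\rho$ be the distance to $\ga_n^\pm$ in an invariant metric. Near $\ga_n^\pm$ the level sets of $\rho$ are the orbits of this torus, so $\dd\theta_n=\dd\rho/X_{\xi_n}\rho$. Exactly as in Lemma \ref{node}, we have
\begin{equation}
X_{\xi_n}\rho=\mp\la_n^\pm\rho+O(\rho^3)\qquad\text{with }\la_n^\pm>0 .
\label{rate}
\end{equation}

Let $r$ be the distance to $\ga_n^\pm$ in the metric $g$. Rescale about a point of $\ga_n^\pm$, with $n$ fixed. In the limit $\rho$ becomes a norm on the normal plane whose logarithm is harmonic, and this must be a multiple of $r$. Hence $\dd\theta_n=\mp\dd r/(\la_n^\pm r)+O(1)$. Integrating by parts outside thin tubes gives
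\[
\int_{L'_n}\langle\dd\theta_n,\dd\phi\rangle\,\dd V=\frac{2\pi}{\la_n^+}\int_{\ga_n^+}\phi\,\psi^3\dd s-\frac{2\pi}{\la_n^-}\int_{\ga_n^-}\phi\,\psi^3\dd s .
\]
Taking $\phi=1$ shows that $\la_n^+$ and $\la_n^-$ have a common value $\la_n$. Put $G_n=\la_n\theta_n/2\pi$.

It remains to show that $\la_n\to0$. By Lemma \ref{imaginary}, the maps $\dd X_\xi|_y$ for $y\in\Gamma$ and $|\xi|=1$ form a bounded family with imaginary eigenvalues. Putting them in triangular form, we see that $\|\dd\Phi_{\tau\xi}|_y\|\le C(1+\tau)^5$ for $\tau\ge0$. Given $\ep>0$, fix $\tau$ for which this bound is less than $e^{\ep\tau}$. Then $\|\dd\Phi_{\tau\xi_n}\|\le e^{\ep\tau}$ along $\ga_n$ for large $n$. As $\ga_n$ is invariant, $\|\dd\Phi_{j\tau\xi_n}\|\le e^{j\ep\tau}$ there for all $j\ge1$. But by \eqref{rate} this flow expands the normal bundle of $\ga_n^-$ at rate $\la_n$. So $\la_n\le\ep$.
\end{proof}

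We extend this smallness from $K_n$ to the whole fibre, using the level set argument of Talenti \cite{Ta}.

\begin{prop}
$\int_{L'_n}|\dd G_n|\,\dd V\to0$.
\label{small}
\end{prop}

\begin{proof}
Let $\ep>0$ be small. By \eqref{thin} and Proposition \ref{potential}, we can choose $K$ and add constants to the $G_n$ so that $\vol(L_n\setminus K_n)\le\ep$ and $|G_n|\le\ep$ on $K_n$, for large $n$. The flux of $G_n$ through each level set is $F=\int_{\ga_n}\psi^3\dd s$, which is bounded by Proposition \ref{orbits}.

Let $v(c)=\vol\{G_n>c\}$, and let $A(c)$ be the area of $\{G_n=c\}$, weighted by $\psi^3$. The coarea formula and the Cauchy--Schwarz inequality give
\[
\int_{L_n'}|\dd G_n|\,\dd V=\int_\R A(c)\,\dd c,\qquad A^2\le-Fv'.
\]
So the range $|c|\le\ep$ contributes at most $(2\ep F\vol L_n)^{1/2}$. For $c>\ep$ we have $v(c)\le\ep$. The $\tilde L_n$ have uniformly bounded mean curvature, so for small $\ep$ the Michael--Simon inequality \cite{MiS} gives $v^{2/3}\le CA$. Hence $A\le-CFv^{-2/3}v'$, and this range contributes at most $3CF\ep^{1/3}$. The range $c<-\ep$ is treated in the same way. As $\ep$ is arbitrary, the proposition follows.
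\end{proof}

This makes the two sides of the annulus close together everywhere, which we now show is impossible.

\begin{prop}
Every component of $\Sing L$ is a point or a circle.
\label{components}
\end{prop}

\begin{proof}
Suppose $\Gamma$ exists. In \eqref{green} let $\phi$ be the distance to $\ga_n^-$ within $\tilde L_n$. Proposition \ref{small} gives $\int_{\ga_n^+}\phi\,\dd s\to0$. As $\phi$ is 1-Lipschitz and $\ga_n^+$ has length at least $d_0$, it follows that $\sup_{\ga_n^+}\phi\to0$.

Choose points $p_1,p_2,p_3,p_4$ in cyclic order on $\ga_n^+$, at mutual distances at least $d_0/3$ in $M$. Join $p_1$ and $p_3$ to $\ga_n^-$ by paths in $\tilde L_n$ whose lengths tend to zero, and let $E_n$ be the union of the $\U(1)$-orbits of their points. As $p_1$ and $p_3$ are fixed by $\U(1)$, the image of $E_n$ in $M$ lies within $o(1)$ of $\{p_1,p_3\}$. Its image in the annulus $\tilde L_n/\U(1)$ consists of two paths from one boundary circle to the other. So $E_n$ separates $p_2$ from $p_4$ in $\tilde L_n$.

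For $i=2,4$, consider the preimage in $\tilde L_n$ of the ball of radius $d_0/6$ about $p_i$, and let $O_i$ be its component containing $p_i$. By monotonicity $\vol O_i\ge v_0$, for some $v_0>0$ independent of $n$. Choose $K$ with $\vol(L\setminus K)<v_0$. By \eqref{thin}, both $O_2$ and $O_4$ meet $K_n$ for large $n$. Also $K_n$ misses $E_n$, since $E_n$ approaches $\Gamma$. So $O_2\cup K_n\cup O_4$ is connected, contains $p_2$ and $p_4$, and misses $E_n$. This is a contradiction.
\end{proof}

\subsection{The second main result}
\label{s64}

We use \v Cech cohomology with real coefficients.

\begin{thm}
Let $L$ be a fibre of a smooth SL fibration of an almost Calabi--Yau $3$-fold, which need not be compact. Suppose $H^3(L)\cong\R$ and $H^2(L)\ne0$. Then $\Sing L$ has at most two components, each a point or a circle. The Euler characteristic $\chi(L)$ is the number of isolated singular points. In particular, $\chi(L)\ge0$.
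\label{main2}
\end{thm}

\begin{proof}
We may suppose $L$ singular. As $\Sing L$ has dimension at most 1, the exact sequence of the pair shows that $H^3_c(L')\cong H^3(L)$, and that $H^2_c(L')\to H^2(L)$ is surjective. By Poincar\'e duality, $L'$ is connected and $H_1(L')\ne0$. So Lemma \ref{circle} and Proposition \ref{components} apply. As $L'$ has a circle factor, its compactly supported Euler characteristic is zero, and $\chi(L)=\chi(\Sing L)$.
\end{proof}

The negative fibres of Gross and Ruan, described in \cite[\S8]{Jo1}, have Betti numbers $1,2,1,1$ and Euler characteristic $-1$. So we deduce:

\begin{cor}
No smooth SL fibration of an almost Calabi--Yau $3$-fold has a negative fibre. In particular, the fibrations of the quintic and its mirror in \cite{Gr2} are not topologically equivalent to smooth SL fibrations, for any complex structure and any K\"ahler form.
\end{cor}

There is also a global consequence.

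\begin{cor}
Let $f:M\to B$ be a smooth SL fibration of a compact almost Calabi--Yau $3$-fold, all of whose fibres have $b^3=1$ and $b^2\ne0$. Suppose that $\Delta$ is a subgraph of a triangulation of $B$, and that $f$ is a topological fibre bundle over each open edge of $\Delta$. Then $\chi(M)\ge0$. So the quintic, with $\chi=-200$, has no such fibration.
\end{cor}

\begin{proof}
The torus bundle over $B\setminus\Delta$ contributes nothing to $\chi(M)$. Each edge has a point outside $\Delta_*$, whose fibre has no isolated singular points. So the edges contribute nothing either, by Theorem \ref{main2}. The vertices contribute nonnegative amounts.
\end{proof}

\noindent{\it Remarks.} We end with the limits of these results. Definition \ref{fibdef}(ii) excludes multiple fibres, and Theorem \ref{main2} does not cover reducible fibres or those with $H^2=0$. Theorem \ref{main1} says nothing about the Ricci-flat form in a given class, whereas Theorem \ref{main2} does apply to it. Neither theorem rules out {\it continuous} SL fibrations. Joyce's further prediction \cite{Jo1} that these generically have discriminants of codimension one is not proved here.

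\begin{thebibliography}{99}
\bibitem{Al} F.J. Almgren, {\it Almgren's big regularity paper}, World Scientific, 2000.
\bibitem{CM} R. Casta\~no-Bernard and D. Matessi, {\it Lagrangian $3$-torus fibrations}, J. Differential Geom. 81 (2009), 483--573.
\bibitem{DSS} C. De Lellis, E. Spadaro and L. Spolaor, {\it Regularity theory for $2$-dimensional almost minimal currents III: Blowup}, J. Differential Geom. 116 (2020), 125--185.
\bibitem{DW} A. Doan and T. Walpuski, {\it Castelnuovo's bound and rigidity in almost complex geometry}, Adv. Math. 379 (2021). arXiv:1809.04731.
\bibitem{Du} J.J. Duistermaat, {\it On global action-angle coordinates}, Comm. Pure Appl. Math. 33 (1980), 687--706.
\bibitem{EM} J.D. Evans and M. Mauri, {\it Constructing local models for Lagrangian torus fibrations}, arXiv:1905.09229.
\bibitem{Fe} H. Federer, {\it Geometric Measure Theory}, Springer, 1969.
\bibitem{Gr1} M. Gross, {\it Special Lagrangian fibrations II: Geometry}, math.AG/9809072.
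\bibitem{Gr2} M. Gross, {\it Topological mirror symmetry}, Invent. Math. 144 (2001), 75--137.
\bibitem{HL} R. Harvey and H.B. Lawson, {\it Calibrated geometries}, Acta Math. 148 (1982), 47--157.
\bibitem{HW} W. Hurewicz and H. Wallman, {\it Dimension Theory}, Princeton, 1941.
\bibitem{Jo1} D. Joyce, {\it Singularities of special Lagrangian fibrations and the SYZ Conjecture}, Comm. Anal. Geom. 11 (2003), 859--907. math.DG/0011179.
\bibitem{Jo2} D. Joyce, {\it Special Lagrangian submanifolds with isolated conical singularities. II. Moduli spaces}, Ann. Global Anal. Geom. 25 (2004), 301--352.
\bibitem{Li} Y. Li, {\it Strominger--Yau--Zaslow conjecture for Calabi--Yau hypersurfaces in the Fermat family}, Acta Math. 229 (2022), 1--53.
\bibitem{MS} D. McDuff and D. Salamon, {\it $J$-holomorphic curves and symplectic topology}, second edition, A.M.S., 2012.
\bibitem{Mc} R.C. McLean, {\it Deformations of calibrated submanifolds}, Comm. Anal. Geom. 6 (1998), 705--747.
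\bibitem{MiS} J.H. Michael and L. Simon, {\it Sobolev and mean-value inequalities on generalized submanifolds of $\R^n$}, Comm. Pure Appl. Math. 26 (1973), 361--379.
\bibitem{NV} A. Naber and D. Valtorta, {\it The singular structure and regularity of stationary varifolds}, J. Eur. Math. Soc. 22 (2020), 3305--3382. arXiv:1505.03428.
\bibitem{RT} T. Rivi\`ere and G. Tian, {\it The singular set of $1$-$1$ integral currents}, Ann. of Math. 169 (2009), 741--794.
\bibitem{Ru} W.-D. Ruan, {\it Lagrangian torus fibrations and mirror symmetry of Calabi--Yau manifolds}, math.DG/0104010.
\bibitem{Si} L. Simon, {\it Lectures on Geometric Measure Theory}, Australian National University, 1983.
\bibitem{SYZ} A. Strominger, S.-T. Yau and E. Zaslow, {\it Mirror symmetry is T-duality}, Nuclear Phys. B479 (1996), 243--259.
\bibitem{Ta} G. Talenti, {\it Elliptic equations and rearrangements}, Ann. Scuola Norm. Sup. Pisa 3 (1976), 697--718.
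\bibitem{Ya} S.-T. Yau, {\it Calabi's conjecture and some new results in algebraic geometry}, Proc. Nat. Acad. Sci. U.S.A. 74 (1977), 1798--1799.
\bibitem{Yu} H. Yuan, {\it An exact K\"ahler form on $(\C^*)^2$ without a global SYZ fibration}, arXiv:2611.10532.
\end{thebibliography}
\end{document}
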